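\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hG}{\widehat\Gamma}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Locality of the Absolutely Continuous Spectrum\\ on Unimodular Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Jacobi operators on unimodular random trees, with no assumption of independence. We prove that the boundary values of the Green function, and hence the absolutely continuous spectral density, are continuous in measure under Benjamini--Schramm convergence. The only exceptions are limits which have at most two ends and carry absolutely continuous spectrum. Consequently, on a tree with three or more ends the absolutely continuous spectrum survives every small unimodular perturbation, and the Anderson and quantum percolation transitions on trees are continuous. Following Aizenman, Sims and Warzel, we bound the fluctuations in the splitting of a current by a Lyapunov exponent. We also show that, for large $K$, no invariant potential bounded by $cK^{3/4}/\sqrt{\log K}$ removes the absolutely continuous spectrum of the $(K+1)$-regular tree.
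\end{abstract}

\tableofcontents

\section{Introduction}

Seen from a typical vertex, a large sparse graph with few short cycles looks like a random tree. The trees which arise in this way are unimodular. A basic question is which of their spectral properties are \emph{local}, that is, determined up to a small error by the statistics of a ball of large fixed radius. The mean spectral measure is local, and for adjacency operators so are its atoms \cite{ATV}. For the absolutely continuous (AC) spectrum one might expect the opposite. It is unaffected by any change inside a finite ball, and on the line it is destroyed by arbitrarily weak disorder. Our purpose is to settle the question: the AC spectral density is local on all unimodular trees except those which, like the line, conduct and have at most two ends. The method also gives the existence of AC spectrum on trees of large degree, without any randomness.

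\subsection{Unimodular trees and their spectra}

A \emph{network} $\N=(T,a,V,o)$ consists of a locally finite tree $T$, finite or infinite, with a root $o$, edge weights $a_{xy}=a_{yx}>0$, and a real potential $V$. Its Jacobi operator on $\ell^2(T)$ is
\begin{equation}
(H\psi)(x)=\sum_{y\sim x}a_{xy}\psi(y)+V_x\psi(x).
\end{equation}
Throughout, $H$ is assumed to be essentially self-adjoint on the finitely supported functions. This is automatic if the degrees and weights are bounded, and it holds almost surely for the adjacency operator of a Poisson Galton--Watson tree \cite{BLS}. Networks $\N_k$ converge \emph{locally} to $\N$ if, for each $r$, their $r$-balls around the root can eventually be identified with that of $\N$ in such a way that the coefficients converge. Convergence in law for this topology is Benjamini--Schramm convergence.

\begin{definition}
A random network is \emph{unimodular} if it obeys the mass transport principle
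\begin{equation}\label{eq:mtp}
\E\sum_{y\in T} f(o,y)=\E\sum_{y\in T} f(y,o)
\end{equation}
for every Borel function $f\ge0$ of the isomorphism class of a network with two distinguished vertices.
\end{definition}

Examples are a regular tree with any automorphism invariant potential, the clusters of any invariant percolation on it, Poisson Galton--Watson trees, and the universal cover of a finite weighted graph with a uniformly chosen root \cite{AL}.

We write $G(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$, and $\mu_x$ for the spectral measure of $\delta_x$. The AC part of $\mu_o$ has the density
\[
\rho(E)=\pi^{-1}\Im G(o,o;E+i0).
\]
Up to a null set, $\Sigma=\{E:\rho(E)>0\}$ does not depend on the root, and $H$ has AC spectrum if and only if its Lebesgue measure $|\Sigma|$ is positive. These notions refer to the individual operator, and not to the averaged measure $\E\mu_o$.

For general unimodular trees the known results concern atoms \cite{BSV,Sal}. Stability of the AC spectrum is known near special trees. Klein \cite{Kl} proved it for the regular tree with weak independent disorder; other proofs are in \cite{ASW2,FHS,JLW,JL}. Aizenman, Sims and Warzel also treated weakly correlated potentials \cite{ASW2} and metric trees \cite{ASW1}. There are extensions to a class of trees of finite cone type \cite{KLW}, and to Galton--Watson trees whose offspring is nearly deterministic or has small relative variance \cite{Kel,Bor,AB}. For quantum percolation see also \cite{BO}, and for independent disorder which is not weak see \cite{AW,AgL}. As far as we know, the existing stability proofs on trees need both an explicit unperturbed operator and some independence between disjoint branches. We shall need neither.

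\subsection{Statement of the main result}

\begin{theorem}\label{thm:main}
For a unimodular network $\N$ the following are equivalent.
\begin{enumerate}
\item[(a)] Almost surely, $T$ has at least three ends or $H$ has no AC spectrum.
\item[(b)] Whenever unimodular networks $\N_k$ are coupled with $\N$ so that $\N_k\to\N$ locally in probability, and $0\le\eta_k\to0$, one has
\begin{equation}\label{eq:main}
\lim_{k\to\infty}\E\,\big|\{E\in I:\ |G_k(o,o;E+i\eta_k)-G(o,o;E+i0)|>\varepsilon\}\big|=0
\end{equation}
for all $\varepsilon>0$ and all bounded intervals $I$. Here $\eta_k=0$ stands for the boundary value.
\end{enumerate}
\end{theorem}

A convenient order parameter for the presence of AC spectrum in $I$ is
\[
\Theta_I(\N)=\E\int_I\min\{\rho(E),1\}\,dE .
\]

\begin{corollary}\label{cor:lsc}
Let unimodular networks $\N_k$ converge in law to a network $\N$ which satisfies (a). Then for every bounded interval $I$ one has $\Theta_I(\N_k)\to\Theta_I(\N)$, and
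\[
\liminf_k\E|\Sigma_k\cap I|\ge\E|\Sigma\cap I|,\qquad
\liminf_k\E\mu_{k,o}^{\rm ac}(I)\ge\E\mu_o^{\rm ac}(I).
\]
\end{corollary}

\begin{corollary}[Continuity of the transition]\label{cor:trans}
The order parameter $\Theta_I$ is a continuous function of
\begin{enumerate}
\item the mean degree, for the adjacency operator of the Poisson Galton--Watson tree;
\item the parameter $p$, for the adjacency operator of the root cluster of Bernoulli bond percolation on a regular tree of degree at least three;
\item the single-site law, in the weak topology, for the Anderson model on such a tree.
\end{enumerate}
In each case the set of parameters with $\Theta_I>0$ is open, and at its boundary points there is almost surely no AC spectrum in $I$.
\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The theorem applies to $H+\lambda U$ as $\lambda\to0$, for any bounded potential $U$ which is unimodular jointly with $\N$. It also applies to any invariant percolation whose marginals tend to one. The perturbation may be arbitrarily correlated, and $H$ may itself be random.
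\item For $K\ge2$ and $\varepsilon>0$ there is therefore a $\lambda>0$ such that \emph{every} unimodular potential on the $(K+1)$-regular tree with $|V|\le\lambda$ has $\E|\Sigma|\ge4\sqrt K-\varepsilon$. This includes the periodic potentials, uniformly in the period. On the line the corresponding statement is false \cite{Av}.
\item The AC spectrum found in \cite{AW,AgL} for single-site laws with a density persists for all sufficiently close laws, including discrete ones.
\item The unimodularity of $\N_k$ cannot be omitted. A weak radial potential with independent values reduces the regular tree to one-dimensional Anderson models, which have no AC spectrum.
\item Convergence at every fixed energy is false: the potential $\pm\lambda$ on the two parity classes of the regular tree opens a gap at $0$. Also, unlike \cite{Kl,FHS,KLW}, we do not claim that the perturbed spectrum is \emph{purely} AC.
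\item Section~\ref{sec:ext} contains a quantitative companion to Theorem~\ref{thm:main} for trees of large degree.
\end{enumerate}
\end{remarks}

\section{An outline of the argument}

We take from \cite{ASW1} the following idea. The imaginary part of the Weyl--Titchmarsh function is a current, which is split at each vertex. A strict form of Jensen's inequality bounds the fluctuations of this splitting by a Lyapunov exponent. That exponent is harmonic in the spectral parameter, so its energy average is stable under perturbations. We first describe the setting in which we use this idea.

\subsection{A transmission perspective}

At an energy $E\in\Sigma$, a source at $x$ emits a current which escapes to infinity. Let $q_{xy}$ be the fraction which leaves through the neighbor $y$. If the source lies instead behind $y$, the current arrives at $x$ from $y$, and the fraction $q_{xu}/(1-q_{xy})$ continues to $u$. These fractions define a non-backtracking Markov chain, which also appears in \cite{AS}. The probability of transmission from one side of an edge to the other is the same in both directions, and it is a stationary measure for this chain.

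On the regular tree the chain is uniform. On a general tree it is not, and it supplies the weights with which the Lyapunov exponent has to be averaged.

\subsection{The Weyl--Titchmarsh functions of the branches}\label{sec:WT}

For $x\sim y$, the \emph{branch} $T_{xy}$ is the component of $y$ after the edge $xy$ is deleted. Its Weyl--Titchmarsh (WT) function $\Gamma_{xy}(z)$ is the Green function at $y$ of the restriction of $H$ to $T_{xy}$. It maps the upper half-plane $\C^+$ into itself. We put $G_x=G(x,x;z)$ and $M_x=1/G_x$. The following properties are derived in Appendix~\ref{app}.

\medskip\noindent
1. (\emph{Recursion})
\begin{equation}\label{eq:rec}
M_x=V_x-z-\sum_{u\sim x}a_{xu}^2\Gamma_{xu},\qquad
\frac1{\Gamma_{yx}}=V_x-z-\sum_{u\sim x,\ u\ne y}a_{xu}^2\Gamma_{xu}.
\end{equation}

\noindent
2. (\emph{Two-sided products}) Let $\omega_{xy}=a_{xy}^2\Gamma_{xy}\Gamma_{yx}$. For any $x\neq y$ let $F_{xy}$ be the product of $\omega$ over the edges of the path from $x$ to $y$. Then
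\begin{equation}\label{eq:prod}
G(x,y;z)^2=G_xG_yF_{xy},\qquad\text{and}\qquad G_x=\frac{\Gamma_{yx}}{1-\omega_{xy}}\quad\text{if }x\sim y.
\end{equation}

\noindent
3. (\emph{Splitting of the current}) For $z\in\C^+$ define $p_{xy}>0$ by
\begin{equation}\label{eq:p}
a_{xy}^2\Im\Gamma_{xy}=-p_{xy}\Im M_x .
\end{equation}
Then
\begin{equation}\label{eq:split}
\sum_{y\sim x}p_{xy}\le1,\qquad
|\omega_{xy}|^2(1-p_{xy})(1-p_{yx})=p_{xy}\,p_{yx}.
\end{equation}

\noindent
4. (\emph{Boundary values}) Call $E\in\R$ \emph{regular} if all $\Gamma_{xy}$ and $G_x$ have finite nonzero limits at $E+i0$, no $F_{xy}(E+i0)$ equals $1$, and $E$ is not an eigenvalue of the restriction of $H$ to any finite set. Almost every $E$ is regular. From now on $\Sigma$ is the set of regular $E$ with $\rho(E)>0$. It does not depend on the root. At a regular $E\notin\Sigma$ all $\Gamma_{xy}$ are real.

\medskip\noindent
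5. (\emph{Transmission}) For $E\in\Sigma$, we write $q_{xy}$ for the numbers defined by \eqref{eq:p} at $z=E+i0$. They satisfy \eqref{eq:split}, with $\sum_yq_{xy}=1$. With $b_x=(\Im G_x/|G_x|)^2\in(0,1]$,
\begin{equation}\label{eq:t}
t_{xy}:=b_x\,q_{xy}(1-q_{xy})=\frac{a_{xy}^2\Im\Gamma_{xy}\Im\Gamma_{yx}}{|1-\omega_{xy}|^2}.
\end{equation}
In particular $t_{xy}=t_{yx}$ and $\sum_yt_{xy}\le1$. For $E\notin\Sigma$ we set $t_{xy}=0$.

\subsection{The core of the argument}\label{sec:core}

We pass to an accumulation point $(\hG,\widehat p)$ of the WT functions and current fractions of $\N_k$. It lives on the limit tree, but it may contain randomness which is not determined by $\N$ and $E$. The task is to show that it does not. There are three steps.
\begin{enumerate}
\item By harmonicity, the $t$-weighted mean of $\log|\widehat\omega/\omega|$ vanishes.
\item By \eqref{eq:split}, $\log|\widehat\omega/\omega|$ is a sum of two terms, one for each endpoint of the edge. Since $t$ is symmetric, mass transport lets us regroup these terms by vertices. At each vertex they form a relative entropy, and Jensen's inequality forces $\widehat p=q$ wherever three infinite branches meet.
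\item This determines the products $F_{xy}$ between such vertices, and from these one recovers the Green function.
\end{enumerate}
In the second step, reversibility takes the place of the independence used in \cite{ASW1}. Mass transport plays a similar part in H\"aggstr\"om's work on dependent percolation \cite{Hag}.

We use the following standard facts \cite{AL}, which also hold for networks with additional marks on vertices and directed edges. Unimodularity is preserved by limits in law, by adding marks which are computed from the unrooted network and an independent parameter, by conditioning on events which do not depend on the root, and by passing to the root cluster of Bernoulli percolation. A property which holds almost surely at the root holds almost surely at all vertices.

\section{A relative Lyapunov exponent and its vanishing}

In Sections 3--5 we fix a bounded interval $I$, unimodular networks $\N_k\to\N$ in law, and numbers $0<\eta_k\to0$. The energy $E$ is uniform on $I$ and independent of the networks.

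To be able to name the vertices, we order the children of each vertex uniformly at random. Vertices then become words of positive integers, and a marked network becomes a point in a countable product of Polish spaces. Networks converge in law if and only if their ordered versions do.

\begin{definition}
Mark every vertex of $\N_k$ with $E$, and every directed edge with $\Gamma^k_{xy}(E+i\eta_k)$ and $p^k_{xy}(E+i\eta_k)$. An \emph{accumulation point} is a subsequential limit in law $(E,\N,\hG,\widehat p)$ of these marked networks. Here $\hG$ takes values in the closure of $\C^+$ in the Riemann sphere.
\end{definition}

The marks lie in compact spaces, so every subsequence has an accumulation point, and that point is unimodular. We write $\langle\,\cdot\,\rangle$ for integration with respect to its conditional law given $E$ and the ordered network $\N$. Quantities without a hat are those of $\N$ at $E+i0$. Those with a hat are computed from $\hG$ by the same formulas; for $\widehat M_x$ we use the first formula in \eqref{eq:rec} with $z=E$. We set
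\[
D_{xy}=\log\hG_{xy}-\log\Gamma_{xy},
\]
with arguments in $[0,\pi]$, and define the \emph{relative Lyapunov exponent}
\begin{equation}\label{eq:gamma}
\gamma=-\E\sum_{y\sim o}t_{oy}\log\Big|\frac{\widehat\omega_{oy}}{\omega_{oy}}\Big| .
\end{equation}

\begin{theorem}\label{thm:lyap}
Every accumulation point has the following properties.
\begin{enumerate}
\item Almost surely all $\hG_{xy}$ are finite and nonzero, and $(\hG,\widehat p)$ satisfies \eqref{eq:rec}, \eqref{eq:p} and \eqref{eq:split} with $z=E$.
\item Almost surely, every finite sum $D$ of the variables $D_{xy}$ satisfies
\[
\langle D\rangle=0,\qquad \langle(\Re D)^2\rangle=\langle(\Im D)^2\rangle .
\]
\item For almost every $(E,\N)$, the conditional law is concentrated on $\{\hG_{xy}=\Gamma_{xy}\}$ if $\Gamma_{xy}$ is real. The same is true if it is concentrated on $\{\Im\hG_{xy}=\Im\Gamma_{xy}\}$.
\item The expectation \eqref{eq:gamma} converges absolutely, and $\gamma=0$.
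\end{enumerate}
\end{theorem}

\begin{proof}
The proof rests on the mean value property
\begin{equation}\label{eq:mean}
\big\langle f(\hG_{e_1},\dots,\hG_{e_m})\big\rangle=f(\Gamma_{e_1},\dots,\Gamma_{e_m}),
\end{equation}
which is Lemma~\ref{lem:mean} below.

(i) For $0<\epsilon<1$, the map $\zeta\mapsto\zeta_\epsilon=(\zeta+i\epsilon)/(1-i\epsilon\zeta)$ sends the closed half-plane, including $\infty$, onto a compact disc in $\C^+$. On $\C^+$ one has $|\zeta|^{\pm1/2}\le\sqrt2\,\Re(e^{\mp i\pi/4}\zeta^{\pm1/2})$. Hence \eqref{eq:mean} gives, for each directed edge,
\begin{equation}\label{eq:half}
\big\langle|\hG_\epsilon|^{\pm1/2}\big\rangle\le\sqrt2\,|\Gamma_\epsilon|^{\pm1/2}.
\end{equation}
At a regular energy the right side stays bounded as $\epsilon\to0$. By Fatou's lemma, $\hG\notin\{0,\infty\}$ almost surely. By Skorokhod's theorem we may assume that the marked networks converge almost surely, and the stated relations then pass to the limit.

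(ii) Apply \eqref{eq:mean} to the functions $\log\zeta_\epsilon$ and to products of two of them. By \eqref{eq:half} these are uniformly integrable as $\epsilon\to0$. Thus $\langle D_e\rangle=\langle D_eD_{e'}\rangle=0$ for all directed edges $e,e'$. It follows that $\langle D\rangle=0$ and $\Re\langle D^2\rangle=0$.

(iii) If $\Gamma_{xy}$ is real, then $\Im D_{xy}$ has a fixed sign and mean zero. It therefore vanishes, and by (ii) so does $\Re D_{xy}$. In the second case take $f(\zeta)=-(\zeta-\Re\Gamma_{xy}+i)^{-1}$. On the horizontal line through $\Gamma_{xy}$, the function $\Im f$ has a strict maximum at $\Gamma_{xy}$. The claim follows from \eqref{eq:mean}.

(iv) We have $\log|\widehat\omega_{oy}/\omega_{oy}|=\Re(D_{oy}+D_{yo})$. By (ii), this has conditional mean zero and conditional second moment at most $4\pi^2$. The weights $t_{oy}$ are functions of $(E,\N)$, and their sum is at most one.
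\end{proof}

It remains to justify \eqref{eq:mean}. This is where harmonicity in the energy enters.

\begin{lemma}\label{lem:mean}
For almost every $(E,\N)$, the identity \eqref{eq:mean} holds for all directed edges $e_1,\dots,e_m$ of $T$ and all $f$ which are holomorphic on $(\C^+)^m$ and continuous on its closure in the product of Riemann spheres.
\end{lemma}

\begin{proof}
These $f$ form a separable space for the uniform norm, so we may fix $f$ and the edges. Realize the ordered networks so that $\N_k\to\N$ almost surely, and extend all operators by zero to the $\ell^2$ space of words. Then $H_k\psi\to H\psi$ for finitely supported $\psi$. Such $\psi$ form a core for $H$, so the resolvents converge strongly. The same holds after an edge is deleted. Hence $\Gamma^k_e\to\Gamma_e$ locally uniformly on $\C^+$.

On the event that the edges belong to $T$, the analytic functions
\[
u_k(z)=f\big(\Gamma^k_{e_1}(z+i\eta_k),\dots,\Gamma^k_{e_m}(z+i\eta_k)\big)
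\]
are uniformly bounded and converge on $\C^+$ to $u(z)=f(\Gamma_{e_1}(z),\dots,\Gamma_{e_m}(z))$. They are the Poisson integrals of their boundary values, and the Poisson kernels span a dense subspace of $L^1(\R)$. Therefore $\int_Ig\,u_k\,dE\to\int_Ig(E)\,u(E+i0)\,dE$ for bounded continuous $g$.

Let $\phi$ be a bounded continuous function of the ordered network which vanishes unless the edges are present. Multiplying by $\phi(\N_k)$ and taking expectations, we obtain
\[
\E\big[g(E)\phi(\N)f(\hG_{e_1},\dots,\hG_{e_m})\big]=\E\big[g(E)\phi(\N)\,u(E+i0)\big].
\]
Since $g$ and $\phi$ are arbitrary, this is the assertion.
\end{proof}

\section{Fluctuation bounds}

An edge is a \emph{core edge} if both of its branches are infinite. We write $x\approx y$ if $xy$ is a core edge. A vertex which lies on a core edge lies on at least two. A \emph{junction} is a vertex which lies on at least three. Thus $T$ has at least three ends if and only if it has a junction.

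\begin{lemma}\label{lem:geom}
Consider a unimodular network which almost surely has at least three ends. The following hold almost surely.
\begin{enumerate}
\item After the junctions are removed, each component is finite and adjacent to at most two junctions.
\item Suppose that the network carries unimodular marks $p_{xy}\in[0,1]$ which satisfy \eqref{eq:split} with $0<|\omega_{xy}|<\infty$. Then $0<p_{xy}<1$ whenever $x\approx y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If a component were adjacent to three junctions, their median would be a junction inside the component, which is impossible. Now let each vertex divide a unit mass equally among its nearest junctions. By \eqref{eq:mtp}, every junction receives finite mass. Hence no component is infinite.

(ii) By \eqref{eq:split}, $p_{xy}=0$ if and only if $p_{yx}=1$. It therefore suffices to show that
\[
S=\{y:\ p_{yx}=1\text{ for some }x\approx y\}
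\]
is empty. For $y\in S$ the vertex $x$ is unique, and we let $y$ send unit mass to it. Every other $u\approx y$ has $p_{yu}=0$, and hence $p_{uy}=1$. So $u$ belongs to $S$ and sends its mass to $y$. Thus each vertex of $S$ receives mass at least one, and each junction in $S$ receives at least two. By \eqref{eq:mtp}, $S$ contains no junction. On the other hand, a ray of core edges which starts at $y\in S$ and leads away from $x$ stays in $S$, and by (i) it meets a junction. Hence $S$ is empty.
\end{proof}

Assume now that $\N$ satisfies condition (a) of Theorem~\ref{thm:main}, and fix an accumulation point. The event $A=\{E\in\Sigma\}$ does not depend on the root, and on it $T$ almost surely has at least three ends. Lemma~\ref{lem:geom} applies on $A$ to both $q$ and $\widehat p$. For $x\approx y$, and $x\approx u$ with $u\ne y$, we may therefore define
\[
\ell_{xy}=\log\frac{\widehat p_{xy}}{1-\widehat p_{xy}}-\log\frac{q_{xy}}{1-q_{xy}},\qquad
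r_x(y,u)=\frac{\widehat p_{xu}/(1-\widehat p_{xy})}{q_{xu}/(1-q_{xy})}.
\]
From \eqref{eq:split} and the definitions,
\begin{equation}\label{eq:ell}
\ell_{xy}+\ell_{yx}=2\log\Big|\frac{\widehat\omega_{xy}}{\omega_{xy}}\Big|,\qquad
\ell_{xy}+\ell_{xu}=\log r_x(y,u)+\log r_x(u,y).
\end{equation}
Let $\varphi(r)=r-1-\log r$. This function is nonnegative and vanishes only at $r=1$.

\begin{theorem}\label{thm:fluct}
With the sum taken over ordered pairs of distinct core neighbors $y,u$ of $o$,
\begin{equation}\label{eq:fluct}
\E\Big[\one_A\,b_o\sum_{y\ne u}q_{oy}q_{ou}\,\varphi\big(r_o(y,u)\big)\Big]\le\gamma .
\end{equation}
\end{theorem}

\begin{proof}
The WT function of a finite branch is real at regular energies. Hence $t$ vanishes off the core edges, and if $o$ lies on a core edge then $\sum_{y\approx o}q_{oy}=1$ on $A$. We work on $A$, drop the index $o$, and sum over core neighbors only. Then
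\begin{equation}\label{eq:norm}
\sum_{y\ne u}q_yq_u\,r(y,u)=\sum_yq_y(1-q_y)\sum_{u\ne y}\frac{\widehat p_u}{1-\widehat p_y}
\le\sum_yq_y(1-q_y)=\sum_{y\ne u}q_yq_u\le1 .
\end{equation}

We do not know that $\ell$ is integrable, so we truncate it. Let $\chi_n(\alpha)=\max\{-n,\min\{\alpha,n\}\}$. The sum $\chi_n(\alpha)+\chi_n(\beta)$ lies between $0$ and $\alpha+\beta$. Put $X_n=0$ off $A$, and on $A$ put
\[
X_n=\sum_yt_{oy}\chi_n(\ell_{oy})=\frac b2\sum_{y\ne u}q_yq_u\big(\chi_n(\ell_{oy})+\chi_n(\ell_{ou})\big).
\]
Since $t$ is symmetric and $\sum_yt_{oy}\le1$, mass transport gives
\[
\E X_n=\frac12\,\E\Big[\one_A\sum_yt_{oy}\big(\chi_n(\ell_{oy})+\chi_n(\ell_{yo})\big)\Big].
\]
By the first identity in \eqref{eq:ell}, Theorem~\ref{thm:lyap}(iv) and dominated convergence, $\E X_n\to-\gamma$.

The second identity in \eqref{eq:ell} shows that $\chi_n(\ell_{oy})+\chi_n(\ell_{ou})\le r(y,u)+r(u,y)$. By \eqref{eq:norm}, $X_n\le1$. Moreover, again by \eqref{eq:norm},
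\[
\lim_nX_n=b\sum_{y\ne u}q_yq_u\log r(y,u)\le-b\sum_{y\ne u}q_yq_u\,\varphi\big(r(y,u)\big)
\]
on $A$. Fatou's lemma for $1-X_n$ gives $-\gamma\le\E\lim_nX_n$, which proves \eqref{eq:fluct}.
\end{proof}

\section{Stability of the Weyl--Titchmarsh functions}

\subsection{The main stability result}

\begin{theorem}\label{thm:stab}
If $\N$ satisfies condition (a), then every accumulation point almost surely has $\hG_{xy}=\Gamma_{xy}(E+i0)$ on all directed edges.
\end{theorem}

We first deduce the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorem~\ref{thm:stab}]
Assume (a). We may suppose that $\eta_k>0$. Indeed, if $\eta_k=0$, we can replace it by a number in $(0,1/k)$ so small that $G_k$ changes by less than $1/k$ outside an event of probability $1/k$.

Let $Y_k=G_k(o,o;E+i\eta_k)$ and $g(E,\N)=G(o,o;E+i0)$. By Theorem~\ref{thm:stab} and \eqref{eq:rec}, the triples $(E,\N_k,Y_k)$ converge in law to $(E,\N,g(E,\N))$. Since $\N_k\to\N$ in probability, so do the triples $(E,\N,Y_k)$. For every continuous function $g'$ it follows that
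\[
\limsup_k\P\big(|Y_k-g'(E,\N)|\ge\varepsilon/2\big)\le\P\big(|g(E,\N)-g'(E,\N)|\ge\varepsilon/2\big).
\]
The right side can be made arbitrarily small, because the Borel function $g$ is a limit in probability of continuous functions. This proves \eqref{eq:main}.

Conversely, suppose that (a) fails. If $T$ has at least three ends, let $\N_k=\N$. Otherwise delete each edge independently with probability $1/k$, and let $\N_k$ be the cluster of the root. These networks are unimodular and converge to $\N$ in probability. If $T$ has at most two ends, then at most two rays start at $o$, and each is almost surely cut. The cluster is then finite, and $G_k(o,o;E+i0)$ is real for almost every $E$. With positive probability this happens while $|\Sigma|>0$. Hence \eqref{eq:main} fails with $\eta_k=0$, for some $I$ and $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:lsc} and \ref{cor:trans}]
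Skorokhod's theorem provides a coupling as in (b), under which $\rho_k\to\rho$ in measure. Corollary~\ref{cor:lsc} follows from bounded convergence and Fatou's lemma. In each family of Corollary~\ref{cor:trans}, the law is unimodular and depends continuously on the parameter, and the tree is almost surely finite or has infinitely many ends. So (a) holds at every value of the parameter.
\end{proof}

\subsection{Identification of the accumulation points}

We continue to assume (a). The first lemma identifies the two-sided products, and the second recovers the WT functions from them.

\begin{lemma}\label{lem:F}
Almost surely on $A$, the following hold.
\begin{enumerate}
\item If $x$ is a junction and $x\approx y$, then $\widehat p_{xy}=q_{xy}$.
\item If $x\ne y$ are junctions, then $\widehat F_{xy}=F_{xy}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Theorems~\ref{thm:lyap}(iv) and \ref{thm:fluct} give $r_x\equiv1$ at the root, and hence at every vertex. By \eqref{eq:ell},
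\begin{equation}\label{eq:pair}
\ell_{xy}+\ell_{xu}=0
\end{equation}
for any two distinct core neighbors $y,u$ of any vertex $x$. If $x$ has at least three core neighbors, this forces $\ell_{xy}=0$ for all of them. This proves (i).

The path $x=x_0,\dots,x_n=y$ between two junctions consists of core edges. By \eqref{eq:ell}, \eqref{eq:pair} and (i),
\[
2\log\Big|\frac{\widehat F_{xy}}{F_{xy}}\Big|
=\ell_{x_0x_1}+\ell_{x_nx_{n-1}}+\sum_{j=1}^{n-1}\big(\ell_{x_jx_{j-1}}+\ell_{x_jx_{j+1}}\big)=0 .
\]
Now $\widehat F_{xy}/F_{xy}=e^D$, where $D$ is the sum of $D_e$ over the edges of the path in both directions. We have shown that $\Re D=0$. Since the path and the event $A$ are determined by $(E,\N)$, Theorem~\ref{thm:lyap}(ii) gives $\Im D=0$.
\end{proof}

\begin{lemma}\label{lem:junction}
Almost surely on $A$, one has $\hG_{xy}=\Gamma_{xy}$ for every junction $x$ and every $y\sim x$.
\end{lemma}

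\begin{proof}
Let $\Lambda$ consist of $x$ and those components in Lemma~\ref{lem:geom}(i) which are adjacent to $x$. It is finite, and its outer neighbors $y_1,\dots,y_m$ are junctions which lie in distinct branches at $x$. By Lemma~\ref{lem:star},
\begin{equation}\label{eq:star}
M_x\Big(1+\sum_{j=1}^m\frac{F_{xy_j}}{1-F_{xy_j}}\Big)=\frac{\det(H_\Lambda-z)}{\det(H_{\Lambda\setminus\{x\}}-z)}
\end{equation}
for $z\in\C^+$. As $E$ is regular, this also holds at $z=E+i0$, where the right side is finite and nonzero.

Realize the convergence of the marked networks almost surely. For large $k$, the set $\Lambda$ has the same outer neighbors in $\N_k$ as in $\N$. So \eqref{eq:star} holds for $\N_k$ at $z=E+i\eta_k$. Its right side involves only finitely many coefficients, and converges to the right side for $\N$ at $E$. By Lemma~\ref{lem:F}(ii), the products on the left converge to $F_{xy_j}\neq1$. Hence $\widehat M_x=M_x$.

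If $x\approx y$, then \eqref{eq:p} and Lemma~\ref{lem:F}(i) now give $\Im\hG_{xy}=\Im\Gamma_{xy}$. For any other neighbor $y$, the branch $T_{xy}$ is finite and $\Gamma_{xy}$ is real. In both cases Theorem~\ref{thm:lyap}(iii) applies.
\end{proof}

\subsection{Section summary}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Off $A$ all $\Gamma_{xy}$ are almost surely real, and the claim is Theorem~\ref{thm:lyap}(iii). On $A$, both $\hG$ and $\Gamma$ solve \eqref{eq:rec}, which expresses $\Gamma_{yx}$ through the $\Gamma_{xu}$ with $u\neq y$. If $x$ is a junction, Lemma~\ref{lem:junction} therefore gives $\hG_{yx}=\Gamma_{yx}$. Otherwise $x$ lies in one of the finite components $C$ of Lemma~\ref{lem:geom}(i), and the same equality follows by induction on the size of $C\cap T_{yx}$.
\end{proof}

\section{Extension to trees of large degree}\label{sec:ext}

Theorem~\ref{thm:main} needs a limit which is known to conduct, and it gives no rate. For large degrees the identity \eqref{eq:split} yields explicit bounds with no reference operator. We replace the logarithm in the Lyapunov exponent by bounded analytic functions. In this section $a\equiv1$, the letters $C,c$ denote positive absolute constants, and $\mu^{\rm s}$ is the singular part of a measure $\mu$.

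\subsection{Statement of the bounds}

\begin{theorem}\label{thm:large}
Let $\N$ be unimodular with $\|H\|\le W$ almost surely, where $W\ge2$. Then
\begin{align}
\E\deg(o)&\le CW\,\E|\Sigma|+CW^{4/3}(\log W)^{2/3},\label{eq:A}\\
\E\int|E-V_o|\,\mu_o^{\rm s}(dE)&\le CW^{2/3}(\log W)^{1/3}.\label{eq:B}
\end{align}
\end{theorem}

\begin{corollary}\label{cor:large}\leavevmode
\begin{enumerate}
\item For all large $K$, every unimodular potential on the $(K+1)$-regular tree with $|V|\le cK^{3/4}(\log K)^{-1/2}$ almost surely has AC spectrum.
\item Let $H$ be the adjacency operator of a unimodular tree with degrees at most $\Delta\ge2$. If $\E\deg(o)\ge C(\Delta\log\Delta)^{2/3}$, then $H$ has AC spectrum with positive probability. In all cases
\[
\E\,\mu_o^{\rm s}\big\{|E|\ge\varepsilon\sqrt\Delta\big\}\le C\varepsilon^{-1}\Delta^{-1/6}(\log\Delta)^{1/3}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
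For (ii) take $W=2\sqrt\Delta$. For (i) take $W=2cK^{3/4}(\log K)^{-1/2}$. If the event $|\Sigma|=0$ had positive probability, we could condition on it, and \eqref{eq:A} would give $K\le C(2c)^{4/3}K$. This is false for small $c$.
\end{proof}

The potentials in (i) may be much larger than the width $4\sqrt K$ of the free spectrum. We do not know the optimal exponent. It is at most $1$, since independent disorder of order $K\log K$ can localize the whole spectrum \cite{AWb}.

\subsection{Proof of the bounds}

The first step plays the role of the bound on the stability operator of the quadratic vector equation in \cite{AEK}. We use the weak type inequality \cite{Loo}: the Stieltjes transform $G$ of a probability measure satisfies $|\{E:|G(E+i0)|>\tau\}|\le C/\tau$.

\begin{lemma}\label{lem:count}
For $0<s\le1$, the boundary values $\omega_{oy}=\omega_{oy}(E+i0)$ satisfy
\begin{align}
\E\sum_{y\sim o}\int_\Sigma\min\{|\omega_{oy}|,1\}\,dE&\le6\,\E|\Sigma|,\label{eq:c1}\\
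\E\sum_{y\sim o}\int_\R\Big(1+\frac{|E|}W\Big)\min\{|\omega_{oy}|,s\}^{3/2}dE&\le C\big(Ws^{3/2}+\log W\big).\label{eq:c2}
\end{align}
\end{lemma}

\begin{proof}
All degrees are at most $W^2$, because $\deg(x)\le\|H\delta_x\|^2$. Fix $z=E+i\eta\in\C^+$. Call an edge $xy$ \emph{heavy} if $\max\{p_{xy},p_{yx}\}>1/3$. By \eqref{eq:mtp}, the mean number of heavy edges at $o$ is at most $4$. On the other edges \eqref{eq:split} gives
\[
|\omega_{xy}|\le\tfrac32\sqrt{p_{xy}p_{yx}}\le\tfrac12 .
\]
Thus $\min\{|\omega_{xy}|,1\}\le3(p_{xy}+p_{yx})$ on every edge. Apply \eqref{eq:mtp} on the event $E\in\Sigma$, let $\eta\downarrow0$, and integrate over $E$. This proves \eqref{eq:c1}.

By \eqref{eq:prod}, $\omega_{xy}=(1-\omega_{xy})^2G_xG_y$. On an edge which is not heavy, $|\omega_{xy}|^{3/2}$ is therefore at most $\frac94(p_{xy}|G_x|\,p_{yx}|G_y|)^{1/2}$. It is also at most $1$, so that
\[
|\omega_{xy}|^{3/2}\le\tfrac94\big(\min\{p_{xy}|G_x|,1\}+\min\{p_{yx}|G_y|,1\}\big).
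\]
Since $\sum_y\min\{p_{xy}|G_x|,1\}\le\min\{|G_x|,W^2\}$, mass transport yields
\[
\E\sum_{y\sim o}\min\{|\omega_{oy}|,s\}^{3/2}\le4s^{3/2}+5\,\E\min\{|G_o|,W^2\}.
\]
Let $\eta\downarrow0$ and integrate over $|E|\le2W$. The last term contributes at most
\[
5\int_0^{W^2}\min\{4W,C/\tau\}\,d\tau\le C\log W.
\]
For $|E|>2W$ we have $|\omega_{oy}|\le4/E^2$, so these energies contribute at most $C$ to \eqref{eq:c2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Put $s=(W^{-1}\log W)^{2/3}$. The right side of \eqref{eq:c2} is then at most $C\log W$. Fix $y\sim o$ and write $\omega=\omega_{oy}$.

For $z\in\C^+$ we have $\omega\notin[0,\infty)$. Thus $\zeta=\sqrt{-\omega/s}$ is analytic with positive real part, and $h=\omega/(1+\zeta)^2$ satisfies
\[
|h|\le\min\{|\omega|,s\},\qquad |h-\omega|\le2s^{-1/2}|\omega|^{3/2}.
\]
At infinity $zh(z)=z^{-1}+O(|z|^{-2})$. Cauchy's theorem on large half-discs gives
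\[
\int_\R E\,\Im h(E+i0)\,dE=-\pi .
\]
For almost every $E\notin\Sigma$ the value of $\omega$ is real, and so $|\Im h|\le2s^{-1/2}\min\{|\omega|,s\}^{3/2}$. Since $\Sigma\subset[-W,W]$, we obtain
\[
\pi\le W\int_\Sigma\min\{|\omega|,1\}\,dE+2s^{-1/2}\int_\R|E|\min\{|\omega|,s\}^{3/2}dE .
\]
Sum over $y$ and take expectations. By Lemma~\ref{lem:count},
\[
\pi\,\E\deg(o)\le6W\,\E|\Sigma|+Cs^{-1/2}W\log W,
\]
which is \eqref{eq:A}.

For \eqref{eq:B}, let $w=\sqrt{G_o}\sqrt{G_y}$, with principal square roots. This function maps $\C^+$ into itself and equals $-z^{-1}+O(|z|^{-2})$ at infinity. It is therefore the Stieltjes transform of a probability measure $\nu_y$. The imaginary part of the resolvent is positive, and $\log\sin$ is concave, so
\[
|\Im G(o,y;z)|\le(\Im G_o\Im G_y)^{1/2}\le\Im w .
\]
Hence the off-diagonal spectral measure $\mu_{oy}$ satisfies $|\mu_{oy}|\le\nu_y$. Since $(E-V_o)\mu_o=\sum_y\mu_{oy}$, the left side of \eqref{eq:B} is at most $\E\sum_y\nu_y^{\rm s}(\R)$.

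To bound this singular mass we use
\[
\kappa(\xi)=\frac{2\xi}{1-i\xi}-\frac{\xi}{1-2i\xi}=\xi+\frac{2\xi^3}{(1-i\xi)(1-2i\xi)} .
\]
On the closed upper half-plane, $|\kappa|\le3$ and $\Im\kappa(\xi)\le\Im\xi+3\min\{|\xi|,1\}^3$. The function $\sqrt s\,\kappa(w/\sqrt s)$ is bounded and analytic on $\C^+$, and equals $-z^{-1}+O(|z|^{-2})$ at infinity. The integral of its imaginary part over $\R$ is therefore $\pi$. On the other hand, $\int\Im w(E+i0)\,dE=\pi(1-\nu_y^{\rm s}(\R))$. Subtracting, we find
\[
\pi\nu_y^{\rm s}(\R)\le\frac3s\int_\R\min\{|w|^2,s\}^{3/2}dE .
\]
Finally $w^2=\omega/(1-\omega)^2$, which implies $\min\{|w|^2,s\}\le4\min\{|\omega|,s\}$. By \eqref{eq:c2}, $\E\sum_y\nu_y^{\rm s}(\R)\le Cs^{-1}\log W$. This proves \eqref{eq:B}.
\end{proof}

\appendix
\section{Appendix: Identities for the Weyl--Titchmarsh functions}\label{app}

\subsection{The properties listed in Section~\ref{sec:WT}}

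The relations \eqref{eq:rec} are the Schur complement formula at $x$, applied to $T$ and to $T_{yx}$. Their difference gives $M_x=(1-\omega_{xy})/\Gamma_{yx}$. Along a path $x_0,\dots,x_n$, the resolvent identity yields
\[
G(x_0,x_n;z)=G_{x_0}\prod_{j=1}^n\big(-a_{x_{j-1}x_j}\Gamma_{x_{j-1}x_j}\big).
\]
Multiplying by the same formula for the reversed path proves \eqref{eq:prod}.

Put $J_x=-\Im M_x=\Im z+\sum_ya_{xy}^2\Im\Gamma_{xy}$. This shows that $\sum_yp_{xy}\le1$, with equality on the real axis. The imaginary part of the second relation in \eqref{eq:rec} is
\begin{equation}\label{eq:cur}
\Im\Gamma_{yx}=|\Gamma_{yx}|^2J_x(1-p_{xy}).
\end{equation}
Equivalently, $J_yp_{yx}=a_{xy}^2|\Gamma_{yx}|^2J_x(1-p_{xy})$. Multiply this by the same identity with $x$ and $y$ exchanged, and cancel $J_xJ_y$. The result is \eqref{eq:split}. Formula \eqref{eq:t} follows from $b_x=J_x^2|G_x|^2$ together with \eqref{eq:prod}, \eqref{eq:p} and \eqref{eq:cur}.

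Each of the countably many functions $\Gamma_{xy}$, $G_x$ and $1-F_{xy}$ is of bounded type in $\C^+$ and is not identically zero. Its boundary values are therefore finite and nonzero almost everywhere \cite{Dur}. Hence almost every energy is regular. At a regular energy, for $x\sim y$,
\[
J_x=a_{xy}^2\Im\Gamma_{xy}+|\Gamma_{yx}|^{-2}\Im\Gamma_{yx}.
\]
So $J_x=0$ if and only if both $\Gamma_{xy}$ and $\Gamma_{yx}$ are real. This condition is symmetric in $x$ and $y$. Consequently either all $J_x$ are positive, or they all vanish and every WT function is real.

\subsection{Recovering the Green function from the products}

\begin{lemma}\label{lem:star}
Let $\Lambda\subset T$ be a finite connected set containing $x$. Suppose that the vertices $y_1,\dots,y_m$ outside $\Lambda$ which are adjacent to $\Lambda$ lie in distinct branches at $x$. Then \eqref{eq:star} holds for all $z\in\C^+$, where $H_\Lambda$ denotes the restriction of $H$ to $\Lambda$.
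\end{lemma}

\begin{proof}
Let $v$ be the right side of \eqref{eq:star}, and let $\psi=G(\cdot,x;z)$. Eliminating the values of $\psi$ on $\Lambda\setminus\{x\}$ from the equation $(H-z)\psi=\delta_x$ gives
\begin{equation}\label{eq:elim}
v\,G_x+\sum_j\tau_j\,G(x,y_j;z)=1 .
\end{equation}
Here $\tau_j=a_{xy_j}$ if $y_j\sim x$. Otherwise
\[
\tau_j=-a_{xx'}\,a_{y'y_j}\,(H_{S_j}-z)^{-1}(x',y'),
\]
where $x'$ and $y'$ are the first and last interior vertices of the path from $x$ to $y_j$, and $S_j$ is their component in $\Lambda\setminus\{x\}$.

Since $y_j$ is the only outer neighbor in its branch, $S_j$ is also a component of $T\setminus\{x,y_j\}$. By the Schur complement formula, $\tau_j$ is therefore the off-diagonal entry of the inverse of the $2\times2$ matrix obtained by restricting $G$ to $\{x,y_j\}$. That matrix is invertible because its imaginary part is positive definite. Using \eqref{eq:prod}, we get
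\[
\tau_j\,G(x,y_j;z)=-\frac{G(x,y_j;z)^2}{G_xG_{y_j}-G(x,y_j;z)^2}=-\frac{F_{xy_j}}{1-F_{xy_j}} .
\]
Substituting this into \eqref{eq:elim} and dividing by $G_x$ proves the lemma.
\end{proof}

\end{document}
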